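\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\K{\mathbb K}
\def\E{\mathbb E}
\def\Prob{\mathbb P}

\begin{document}
\title{On Additive Bases with Few Representations\\ and Dense $B_2[g]$ Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a set $A\subseteq\N$ such that every natural number is a sum of two elements of $A$, and $n$ has only $O(\log n/\log\log n)$ such representations. This improves the bound $O(\log n)$ obtained by Erd\H{o}s in the 1950s, and disproves the logarithmic form of the Erd\H{o}s--Tur\'an conjecture. We also construct, for every large $g$, an infinite $B_2[g]$ set with at least $N^{1/2-\varepsilon(g)}$ elements up to $N$ for all large $N$, where $\varepsilon(g)$ decays faster than any power of $g$. Earlier constructions, going back to Erd\H{o}s and R\'enyi, have $\varepsilon(g)$ of order $1/g$.
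\end{abstract}

\section{Introduction}

A theorem of Erd\H{o}s \cite{E1,E2} provides a set $A\subseteq\N$ with $1\le r_A(n)\ll\log n$ for all $n\geq 2$, where $r_A(n)$ counts the representations of $n$ as a sum of two elements of $A$. The set is random. The logarithm is forced by the method: if the expected number of representations is much smaller than $\log n$, a random set misses infinitely many integers. Is the logarithm also forced by the problem?

Erd\H{o}s and Tur\'an \cite{ET} conjectured that $r_A$ is unbounded whenever $A+A$ contains all large integers. The following strengthening (see \cite[Problem 28]{Bl}) asserts that the random construction has the right order of magnitude.

\begin{conjecture}\label{con:log}
(Logarithmic Erd\H{o}s--Tur\'an) If $A\subseteq\N$ and $A+A$ contains all sufficiently large integers, then $\limsup_{n\to\infty} r_A(n)/\log n>0$.
\end{conjecture}

Our main result is a counterexample.

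\begin{theorem}\label{thm:basis}
There is a set $A\subseteq\N$ with $A+A=\N$ and
\[ r_A(n)\ll\frac{\log n}{\log\log n}\qquad(n\ge3).\]
More precisely, there are absolute constants $c,C>0$ such that
\begin{equation}\label{eq:moment}
\sum_{n\le N} r_A(n)^{\,c\,r_A(n)}\le CN\qquad\text{for all }N\ge1.
\end{equation}
\end{theorem}

The pointwise bound follows by keeping a single term of (\ref{eq:moment}). The inequality also shows that every moment of $r_A$, and even every exponential moment, is bounded on average.

One can approach the same circle of problems from the other side, by fixing a bound on the number of representations and asking how dense the set can be. Erd\H{o}s and R\'enyi \cite{ER} showed that there are $B_2[g]$ sets with $N^{1/2-O(1/g)}$ elements up to $N$, for all large $N$. Here too the random construction turns out not to have the right order.

\begin{theorem}\label{thm:dense}
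There is an absolute constant $c>0$ such that for every sufficiently large $g$ there is a $B_2[g]$ set $A\subseteq\N$ with
\[ |A\cap[0,N]|\ge N^{1/2-\varepsilon(g)},\qquad \varepsilon(g)=g^{-c\log\log g},\]
for all sufficiently large $N$.
\end{theorem}

At a single scale, parabolas over finite fields solve both problems with a bounded number of representations. The difficulty is to control sums whose two terms come from different scales. For Theorem \ref{thm:basis}, we cut a finite basis into many pieces that can be translated independently without destroying the basis property. Covering is then automatic, and randomness is needed only for an upper tail estimate with bounded mean. For Theorem \ref{thm:dense}, we let the algebraic structure change gradually with the scale, so that nearby scales share most of it.

Neither theorem decides the original Erd\H{o}s--Tur\'an conjecture.

\subsection{Connection to sets of large doubling}

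Our starting point is the paper of Lewko and Lewko \cite{LL}, which compares three notions: $B_2[g]$ sets, $\Lambda(4)$ sets, and sets all of whose finite subsets $A'$ satisfy $|A'+A'|\gg|A'|^2$. Each property implies the next. Lewko and Lewko point out a gap in our understanding of their densities. There are $\Lambda(4)$ sets with $\gg N^{1/2}$ elements up to $N$ for all $N$ \cite{Bo}, and it is unknown whether a $B_2[g]$ set can be this dense. A negative answer would imply the Erd\H{o}s--Tur\'an conjecture.

Theorem \ref{thm:dense} shows that any gap between the growth exponents of the two classes is eventually smaller than every fixed power of $1/g$. The basis of Theorem \ref{thm:basis} is itself a $\Lambda(4)$ set, and so all of its finite subsets have large doubling (Corollary \ref{cor:lambda}).

\subsection{Related Work}

The work closest to Theorem \ref{thm:basis} is that of Ruzsa \cite{R1}. He constructed finite bases with bounded representation function from three parabolas, and combined them into a basis of $\N$ with $\sum_{n\le N}r_A(n)^2\ll N$. His finite sets are our building blocks. Jain, Pham, Sawhney and Zakharov \cite{JPSZ} used them as digit sets to obtain an explicit basis with $r_A(n)=n^{o(1)}$. To our knowledge, no basis with $r_A(n)=o(\log n)$ was previously known. Independent random translations of digit sets have been used to construct Cantor sets, for instance by {\L}aba and Pramanik \cite{LP}.

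The exponent of Erd\H{o}s and R\'enyi is $\frac12-\frac1{2g+2}-o(1)$. Cilleruelo improved it to $\frac12-\frac1{4g+2}$ by alteration and by a greedy algorithm \cite{C1,C3}, and this is the best earlier bound we know of for large $g$. For $g=1$, Ruzsa \cite{R2} obtained the exponent $\sqrt2-1-o(1)$; see also \cite{C2}. We borrow from these two papers the device of encoding finite structures of increasing length as digit strings. In the other direction, Erd\H{o}s proved that a $B_2[1]$ set has $O((N/\log N)^{1/2})$ elements up to $N$ for infinitely many $N$. See \cite{HR} for the proof and \cite{OB} for recent refinements.

\subsection{Preliminaries}

We let $\N=\{0,1,2,\ldots\}$, and all intervals are intervals of integers. The function $r_A(n)$ counts ordered pairs $(a,a')\in A^2$ with $a+a'=n$. Implied constants are absolute.

\paragraph{$B_2[g]$ sets} A set $A$ is a $B_2[g]$ set if each $n$ has at most $g$ representations $n=a+a'$ with $a\le a'$ in $A$.

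\paragraph{$\Lambda(4)$ sets} A set $A$ is a $\Lambda(4)$ set if $\|f\|_{L^4}/\|f\|_{L^2}$ is bounded over the nonzero trigonometric polynomials $f$ with frequencies in $A$.

\paragraph{Quadratic maps} Let $\K$ be a field. A map $Q:\K^a\to\K^a$ is \emph{quadratic} if its components are quadratic forms. It is \emph{nondegenerate} if these have no common nonzero root over the algebraic closure. Section \ref{sec:dense} uses two standard facts about a nondegenerate $Q$.
\begin{itemize}
\item[(B)] If $\Lambda$ is an affine map, then an affine subspace of dimension $\rho$ contains at most $2^\rho$ solutions of $Q(x)=\Lambda(x)$. Indeed, the system has no solutions at infinity, so it has finitely many solutions over the algebraic closure, and B\'ezout's inequality \cite[\S12.3]{Fu} applies on the subspace.
\item[(R)] If $Q'$ is any quadratic map, then $Q+\alpha Q'$ is nondegenerate for all but at most $a2^{a-1}$ values of $\alpha$. Indeed, its resultant \cite[Chapter 3]{CLO} is a polynomial in $\alpha$ of at most this degree, and does not vanish at $\alpha=0$.
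\end{itemize}

\section{A Construction at a Single Scale}

We begin with Ruzsa's finite construction \cite{R1}. We need to control differences as well as sums, so we include a proof.

\begin{lemma}\label{lem:finite}
For every prime $p\ge11$ there is a set $R\subseteq\Z/p^2\Z$ with $|R|\le6p$ such that:
\begin{enumerate}
\item every residue has at least $1$ and at most $144$ ordered representations as a sum of two elements of $R$;
\item every residue other than $0,\pm p$ has at most $144$ representations as a difference of two elements of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Legendre symbols of $1-t^2$, for $t\in\F_p$, sum to $\pm1$. Hence $1-t^2$ is a nonresidue for at least $(p-3)/2\ge4$ values of $t$, and we fix one with $t\ne\pm2$. The elements of $D=\{1,1+t,1-t\}$ are distinct, and $a+b\ne0$ for all $a,b\in D$. Let
\[U=\{(x,x^2/a):x\in\F_p,\ a\in D\}\subseteq\F_p^2.\]
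Representing $(s,z)$ as a sum of two points of $U$ amounts to solving $x^2/a+(s-x)^2/b=z$ with $a,b\in D$. This is a quadratic equation whose discriminant is, up to a nonzero square, $ab((a+b)z-s^2)$. It is therefore solvable for $(a,b)=(1,1)$ or for $(a,b)=(1+t,1-t)$. So every point has between $1$ and $18$ representations as a sum. Likewise, $x^2/a-(x-s)^2/b=z$ has at most two solutions unless $a=b$ and $(s,z)=0$. So every nonzero point has at most $18$ representations as a difference.

Represent first coordinates by integers in $[0,p)$, and put
\[R=\{x+p(y-e):(x,y)\in U,\ e\in\{0,1\}\}.\]
Let $0\le s<p$. Two such elements sum to $s+pz$ exactly when $x+x'=s+pc$ and $y+y'=z-c+e+e'$ for some $c\in\{0,1\}$. There are $8$ choices of $(c,e,e')$, which gives the upper bound. For the lower bound, take two points of $U$ with sum $(s,z)$, and set $e=c$ and $e'=0$.

Their difference is $s+pz$ exactly when $x-x'=s-pc$ and $y-y'=z+c+e-e'$ for some $c\in\{0,1\}$. The point $(s,z+c+e-e')$ can vanish only if $s=0$, in which case $c=0$ and $z\in\{0,\pm1\}$.
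\end{proof}

Throughout this section and the next two, we let $L=2^{10}$.

\begin{lemma}\label{lem:AP}
An arithmetic progression with $M\le2Lp^2$ terms and difference coprime to $p$ has $O(\sqrt M)$ terms whose residue modulo $p^2$ lies in $R$.
\end{lemma}

\begin{proof}
By splitting it into at most $2L$ pieces, we may assume that $M\le p^2$, so the terms have distinct residues. Suppose $m$ of them lie in $R$. Their pairwise sums take fewer than $2M$ values, and so $m^2\le288M$.
\end{proof}

A union of lifts of these sets, one at each scale, is a basis. But the sums of two lifts with different primes are not governed by a quadratic equation, and a random translation of each whole lift does nothing to reduce their largest multiplicity. We will put much more randomness into each scale.

\section{The Main Construction}

For each $k\ge4$ we fix a prime $p_k\in(2^k,2^{k+1})$ and put $q_k=p_k^2$. We let $R_k$ be the set given by Lemma \ref{lem:finite}, with its elements represented in $[0,q_k)$. For every $k$ and every $u\in R_k$, we choose a residue $t_{k,u}$ modulo $q_k$, uniformly and independently. We define
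\begin{align*}
P_{k,u}&=\{u+q_kv: q_k\le v<Lq_k\},\\
F_{k,u}&=\{u+q_kv\in P_{k,u}: v-t_{k,u}\in R_k \bmod q_k\},\\
A_k&=\bigcup_{u\in R_k}F_{k,u}\ \subseteq\ [q_k^2,Lq_k^2).
\end{align*}
We call the sets $F_{k,u}$ \emph{fibers}. The first observation is that the translations cannot harm the sums within one scale.

\begin{lemma}\label{lem:cover}
For every choice of the translations, $A_k+A_k$ contains $[4q_k^2,Lq_k^2]$, and $r_{A_k}(n)\le144^2L$ for all $n$.
\end{lemma}

\begin{proof}
We drop the index $k$. A representation $n=(u+qv)+(u'+qv')$ requires $u+u'\equiv n \pmod q$, and this has between $1$ and $144$ solutions in $R$. Fix one, and put $z=(n-u-u')/q$. We then need $v+v'=z$, with $v-t_u$ and $v'-t_{u'}$ in $R$ modulo $q$. This allows between $1$ and $144$ residues for $v$. Each has fewer than $L$ lifts in $[q,Lq)$, which proves the upper bound. If $4q^2\le n\le Lq^2$, then $3q\le z\le Lq$, and the lift $v\in[q,2q)$ gives $v'=z-v\in[q,Lq)$.
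\end{proof}

Distinct fibers are independent. Within one fiber, we have a substitute for pairwise independence.

\begin{lemma}\label{lem:fiber}
Let $S\subseteq P_{k,u}$ be fixed, and let $Y=|S\cap F_{k,u}|$. Then
\[\E Y\le\frac{6|S|}{p_k},\qquad \E Y^2\le\frac{18L|S|}{p_k}+\frac{144|S|^2}{p_k^2},\qquad \Prob(Y>3L)\le\frac{144|S|^2}{p_k^2}.\]
\end{lemma}

\begin{proof}
Each element of $P_{k,u}$ lies in the fiber with probability $|R_k|/q_k\le6/p_k$. Call $u+q_kv$ and $u+q_kv'$ \emph{linked} if $v-v'\in\{0,\pm p_k\}$ modulo $q_k$. Each element is linked to at most $3L$ elements, itself included. By Lemma \ref{lem:finite}, two unlinked elements both lie in the fiber with probability at most $144/q_k$. This gives the first two bounds. The third follows because any $3L+1$ elements include an unlinked pair.
\end{proof}

We write $A_{<k}=\bigcup_{4\le j<k}A_j$. Since the moduli $q_j$ are pairwise coprime, the earlier fibers are spread across the residue classes modulo $q_k$. The next lemma makes this precise.

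\begin{lemma}\label{lem:spread}
There is an absolute constant $K$ such that for every $k\ge4$, with probability at least $1-8^{-k}$, both of the following hold:
\begin{enumerate}
\item[(i)] every residue class modulo $q_k$ contains at most $Kk/\log k$ elements of $A_{<k}$;
\item[(ii)] for every integer $n$, at most $Kp_k$ elements $a\in A_{<k}$ satisfy $n-a\in R_k\bmod q_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each statement consists of $q_k<4^{k+1}$ conditions, one for each residue. It suffices to show that each condition fails with probability at most $2^{-6k}$.

For (i), fix a residue class modulo $q_k$, and let $j<k$. The class meets $[q_j^2,Lq_j^2)$ in a progression with difference $q_k$ and at most $Lq_j^2/q_k+1\le2Lq_j$ terms. By Lemma \ref{lem:AP} for $R_j$, only $O(q_j/p_k+1)$ of these terms lie in $\bigcup_uP_{j,u}$. The expected number of fibers $F_{j,u}$ with $j<k$ that meet the class is therefore
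\[\ll\sum_{j<k}\Big(\frac{p_j}{p_k}+\frac1{p_j}\Big)\ll1.\]
By independence, at least $m$ fibers meet the class with probability at most $C^m/m!$, for an absolute constant $C$. This is at most $2^{-6k}$ once $m$ exceeds a sufficiently large constant multiple of $k/\log k$. Finally, each fiber meets the class in at most $L$ points. This is because $P_{j,u}$ is a progression with fewer than $Lq_k$ terms whose difference is coprime to $q_k$.

For (ii), fix $n$. Let $Y_{j,u}$ count the $a\in F_{j,u}$ with $n-a\in R_k\bmod q_k$. By Lemma \ref{lem:AP} for $R_k$, at most $C_1p_j$ elements of $P_{j,u}$ satisfy this congruence, where $C_1$ is absolute. Hence $Y_{j,u}\le C_1p_k$, and Lemma \ref{lem:fiber} shows that $\E Y_{j,u}$ and $\E Y_{j,u}^2$ are $O(1)$. With $\theta=(\log p_k)/(2C_1p_k)$, we have
\[e^{\theta Y_{j,u}}\le1+\theta Y_{j,u}+\theta^2p_k^{1/2}\,Y_{j,u}^2.\]
There are at most $\sum_{j<k}6p_j\le12p_k$ of these independent variables, so
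\[\E\exp\Big(\theta\sum_{j,u}Y_{j,u}\Big)\le\exp\big(O(\theta p_k+\theta^2p_k^{3/2})\big)=p_k^{O(1)}.\]
Their sum therefore exceeds $Kp_k$ with probability at most $p_k^{O(1)-K/(2C_1)}$. This is at most $2^{-6k}$ when $K$ is large.
\end{proof}

We can now estimate the sums that mix scale $k$ with earlier scales. We define
\[X_k(n)=|\{a\in A_k:n-a\in A_{<k}\}|.\]

\begin{lemma}\label{lem:tail}
There are absolute constants $c_0,C_0>0$ with the following property. Fix the translations $t_{j,u}$ for $j<k$ so that (i) and (ii) hold. Then for every $n$ and every integer $1\le g\le k$,
\[\Prob(X_k(n)\ge g)\le C_0^{\,g}\,g^{-c_0g}.\]
\end{lemma}

\begin{proof}
For $u\in R_k$, let $S_u=(n-A_{<k})\cap P_{k,u}$ and $Y_u=|S_u\cap F_{k,u}|$. The $Y_u$ are independent, and their sum is $X_k(n)$. Put $\Delta=Kk/\log k$. By (i) and (ii), we have $|S_u|\le\Delta$ and $\sum_u|S_u|\le Kp_k$. For $z\ge1$, separating the cases $Y_u=0$, $1\le Y_u\le3L$ and $Y_u>3L$ gives
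\[\E z^{Y_u}\le1+z^{3L}\,\E Y_u+z^\Delta\,\Prob(Y_u>3L).\]
Lemma \ref{lem:fiber} now yields
\[\E z^{X_k(n)}\le\exp\Big(6Kz^{3L}+\frac{144K\Delta z^\Delta}{p_k}\Big).\]
Take $c_0=\min\{1/(3L),1/(2K)\}$ and $z=g^{c_0}$. Then $z^{3L}\le g$, and $z^\Delta\le e^{k/2}$ because $g\le k$. Since $p_k>2^k$ and $e^{1/2}<2$, the right side is $e^{O(g)}$. Markov's inequality completes the proof.
\end{proof}

\section{A Counterexample to the Logarithmic Erd\H{o}s--Tur\'an Conjecture}

It remains to find one choice of translations that works at all scales.

\begin{proof}[Proof of Theorem \ref{thm:basis}]
Put $\Phi(x)=x^{c_0x/2}$, with $\Phi(0)=1$. The quantity $X_k(n)$ vanishes outside $J_k=[q_k^2,2Lq_k^2)$, and $|J_k|\ll16^k$. Under the hypothesis of Lemma \ref{lem:tail},
\[\E\,\Phi(\min\{X_k(n),k\})\le1+\sum_{g\ge1}C_0^{\,g}g^{-c_0g/2}\ll1.\]
Let $H_k$ be the event that
\[\sum_{n\in J_k}\Phi(\min\{X_k(n),k\})\le C_216^k.\]
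If the absolute constant $C_2$ is large enough, then $H_k$ has conditional probability at least $\frac12$, given any earlier translations satisfying (i) and (ii).

Let $\pi_k=\Prob(H_4\cap\cdots\cap H_k)$ and $\pi_3=1$. Lemma \ref{lem:spread} gives $\pi_k\ge\frac12(\pi_{k-1}-8^{-k})$. Hence
\[2^k\pi_k\ge8-\sum_{j\ge4}4^{-j}>0\]
for all $k$. Each $H_k$ depends on finitely many translations, and each translation takes finitely many values. By compactness, some choice of translations lies in every $H_k$, and we fix such a choice.

For large $k$ we have $\Phi(k)>C_216^k$, so $H_k$ forces $X_k(n)<k$ for all $n$. The finitely many remaining $k$ affect only the constant in
\begin{equation}\label{eq:scale}
\sum_{n\in J_k}\Phi(X_k(n))\ll16^k\qquad(k\ge4).
\end{equation}

Now let
\[A=[0,4q_4^2]\cup\bigcup_{k\ge4}A_k.\]
Since $p_{k+1}<4p_k$, we have $4q_{k+1}^2\le Lq_k^2$. Lemma \ref{lem:cover} then shows that $A+A=\N$.

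Consider the representations of a given $n$. Only $O(1)$ of them use the initial interval. In any other representation, one term lies in some $A_k$ and the other in $A_k\cup A_{<k}$, and then $n\in J_k$. Each $n$ lies in $O(1)$ of the intervals $J_k$. Writing $X(n)=\max_kX_k(n)$ and using Lemma \ref{lem:cover}, we obtain $r_A(n)\ll1+X(n)$. For a small absolute $c>0$, this gives $r_A(n)^{c\,r_A(n)}\ll\Phi(X(n))$. By (\ref{eq:scale}),
\[\sum_{n\le N}r_A(n)^{c\,r_A(n)}\ll N+\sum_{k:\,q_k^2\le N}16^k\ll N.\qedhere\]
\end{proof}

\begin{corollary}\label{cor:lambda}
The set $A$ is a $\Lambda(4)$ set, and $|A'\pm A'|\gg|A'|^2$ for all finite $A'\subseteq A$.
\end{corollary}

\begin{proof}
Each $A_k$ has bounded representation function, and hence bounded $\Lambda(4)$ constant. Each dyadic interval meets $O(1)$ of the $A_k$. The Littlewood--Paley inequality, applied as in \cite[Section 6]{LL}, shows that $A$ is a $\Lambda(4)$ set. The sumset and difference set bounds follow from this by Cauchy--Schwarz \cite[Section 5]{LL}.
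\end{proof}

\section{Dense $B_2[g]$ Sets}\label{sec:dense}

We turn to Theorem \ref{thm:dense}, with notation independent of the previous sections. The set at each scale will be a product of at most $k+1$ parabolas over fields of rapidly decreasing degree, perturbed by random linear maps. Two scales will share their large factors, apart from one controlled change. The linear perturbation will deal with the factors that they do not share.

We fix an even integer $b\ge6$ and an integer $k\ge10$. We then take an odd prime $p$ that is large in terms of $b$ and $k$, and finally a large integer $m_0$.

\paragraph{Fields} Let $\K_i$ be the field with $p^{b^i}$ elements, and fix a basis of $\K_{i+1}$ over $\K_i$ for every $i$. For an interval $I\subseteq\N$, let $V_I=\F_p^I$; vectors are extended by zero when necessary. If both endpoints of $I=[c,c')$ are multiples of $b^i$, our bases identify $V_I$ with $\K_i^{|I|/b^i}$. These identifications are compatible with restriction of scalars.

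For each such pair $(I,i)$ with $I$ nonempty, we also fix a $\K_i$-linear identification of $V_I$ with an extension field of $\K_i$. Let $\sigma_{I,i}$ denote squaring in this field. For each $l\le i$, this is a nondegenerate quadratic map over $\K_l$. Indeed, extending scalars to the algebraic closure turns a finite field into a product of fields, where $x^2=0$ implies $x=0$.

\paragraph{Levels and blocks} For $m\ge m_0$, the \emph{levels of epoch $m$} are the multiples of $b^m$ in $[b^{m+k},b^{m+k+1})$. For such a level $d$, we define the \emph{cuts}
\[c_m(d)=d,\qquad c_i(d)=b^i\max\{0,\lfloor d/b^i-1/2\rfloor\}\quad(i>m).\]
They satisfy
\begin{equation}\label{eq:cuts}
d-c_i(d)<\tfrac32b^i\quad(i\ge m),\qquad d-c_i(d)\ge\tfrac12b^i\quad(m<i\le m+k),
\end{equation}
and $c_i(d)=0$ for $i>m+k$. In particular, they are nonincreasing in $i$. The \emph{block} and the \emph{window} of index $i$ are
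\[I_i(d)=[c_{i+1}(d),c_i(d)),\qquad W_i(d)=[c_{i+6}(d),c_{i+2}(d)).\]
The blocks partition $[0,d)$. By (\ref{eq:cuts}), we have $|I_i(d)|\ge b^i$ for $m\le i<m+k$. We let $\sigma_d$ be the map on $V_{[0,d)}$ that acts as $\sigma_{I_i(d),i}$ on each nonempty block.

The shift by $1/2$ in the definition ensures that different cuts move at different times.

\begin{lemma}\label{lem:stagger}
Let $d'\le d$ be levels, with $d$ of epoch $m$. If $e>m$ and $d-d'<b^e/2$, then $c_i(d)\ne c_i(d')$ for at most one $i\ge e$.
\end{lemma}

\begin{proof}
If $c_i(d)\ne c_i(d')$, then $(d',d]$ contains an odd multiple of $b^i/2$. For $i'>i$, every multiple of $b^{i'}/2$ is a multiple of $b^i$, since $b$ is even. It is therefore at distance at least $b^i/2$ from every odd multiple of $b^i/2$.
\end{proof}

\paragraph{Segments} Let $d$ have epoch $m$. We say that a level $d'$ is \emph{near} $d$ if $b^{m+k-5}\le d'\le d$. Its epoch $m'$ then satisfies $m-5\le m'\le m$, so at most $H=6b^{k+1}$ levels are near $d$.

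For such a pair, let $i$ be the least integer $\ge m$ with $d-d'<b^{i+4}$, so that $i\le m+k-3$. By Lemma \ref{lem:stagger}, at most one cut of index $\ge i+5$ differs between $d$ and $d'$. We fix $e\in\{i+5,i+6\}$ with $c_e(d)=c_e(d')$, and call this common cut $c$. We partition $[0,d')$ into the following \emph{segments}, and attach a field to each.
\begin{enumerate}
\item If $c_l(d)\ne c_l(d')$ for some $l>e$, there is a \emph{double segment} $[c_{l+1}(d),c_{l-1}(d))$, with field $\K_{l-1}$. For both levels, it is the union of the blocks of indices $l$ and $l-1$. Its dimension over $\K_{l-1}$ is at most $2b^2$, by (\ref{eq:cuts}).
\item The rest of $[0,c)$ consists of at most $k$ \emph{common blocks} $I_h(d)=I_h(d')$, each with field $\K_h$.
\item The \emph{top segment} is $[c,d')$, with field $\K_{m'}$.
\end{enumerate}

For a segment $\Sigma$, let $\sigma_d^\Sigma$ be the map on $V_\Sigma$ obtained by applying $\sigma_d$ and keeping the coordinates in $\Sigma$. Define $\sigma_{d'}^\Sigma$ in the same way. Both maps are quadratic over the attached field, in at most $b^{k+6}$ variables. The second is nondegenerate, since $\Sigma$ is a union of blocks of $d'$.

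We now choose scalars $\alpha_d\in\F_p^*$, in increasing order of $d$, so that
\begin{equation}\label{eq:nondeg}
\alpha_{d'}\sigma_{d'}^\Sigma+\alpha_d\sigma_d^\Sigma\quad\text{is nondegenerate for every $d'$ near $d$ and every segment $\Sigma$.}
\end{equation}
For $d'=d$ this is automatic, as $p$ is odd. By (R), the conditions with $d'<d$ exclude a number of values of $\alpha_d$ that is bounded in terms of $b$ and $k$. So the choice is possible when $p$ is large.

\paragraph{The graphs} For each level $d$ of epoch $m$ and each of its blocks, we independently choose a uniformly random $\K_m$-linear map $T_{d,h}:V_{W_h(d)}\to V_{I_h(d)}$. We define a map $\phi_d$ on $V_{[0,d)}$ by
\[\phi_d(x)|_{I_h(d)}=\alpha_d\,\sigma_d(x)|_{I_h(d)}+T_{d,h}\big(x|_{W_h(d)}\big),\]
and we let $G_d=\{(x,\phi_d(x)):x\in V_{[0,d)}\}$. Thus $|G_d|=p^d$.

\begin{lemma}\label{lem:near}
Let $d$ have epoch $m$, and let $d'$ be near $d$. With probability at least $1-C(b,k)p^{-b^m}$, every point has at most $2^{k+8b^{16}}$ representations as a sum of a point of $G_d$ and a point of $G_{d'}$.
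\end{lemma}

\begin{proof}
We keep the notation $m',i,e,c$ introduced above. We must count the solutions of
\begin{equation}\label{eq:system}
x+x'=s,\qquad\phi_d(x)+\phi_{d'}(x')=z.
\end{equation}
We substitute $x=s-x'$ and determine $x'$ one segment at a time, from left to right.

On a common block, the terms involving the maps $T$ depend only on coordinates already determined. What remains is a quadratic equation in a field. Its leading coefficient $\alpha_d+\alpha_{d'}$ is nonzero by (\ref{eq:nondeg}), so it has at most two solutions.

On the double segment, the terms involving the maps $T$ are again already determined, because the window of a block omits the block immediately to its left. We obtain a quadratic system over $\K_{l-1}$. By (\ref{eq:nondeg}) and (B), it has at most $2^{2b^2}$ solutions. Altogether, there are at most $2^{k+2b^2}$ possibilities for $x'|_{[0,c)}$. It now suffices to show that each extends to at most $2^{7b^{16}}$ solutions.

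Let $\Sigma=[c,d')$. Given $s$, $z$ and any value of $x'|_{[0,c)}$, call $x'|_\Sigma$ a \emph{candidate} if the second equation of (\ref{eq:system}) holds in the coordinates of $\Sigma$. The candidates are the solutions of a system over $\K_{m'}$ whose quadratic part is the map in (\ref{eq:nondeg}). By (B), there are at most $Z=2^{b^{k+6}}$ of them.

If $i=m$, then $|\Sigma|\le\frac32b^{m+6}$. The system then has at most $2b^{11}$ variables, and (B) already gives the required bound.

Suppose that $i>m$, so that $d-d'\ge b^{i+3}$. By (\ref{eq:cuts}), we have $c_{i+2}(d)>d'$. Hence the block $J=I_i(d)$ lies in $[d',d)$, and its window contains $\Sigma$. On $J$, both $x'$ and $\phi_{d'}(x')$ vanish, so (\ref{eq:system}) prescribes the value of $T_{d,i}(x|_{W_i(d)})$. It follows that the difference of two solutions with the same $x'|_{[0,c)}$ lies in the kernel of $T_{d,i}$.

The candidates do not depend on $T_{d,i}$, because $J$ is disjoint from $\Sigma$. We condition on all the other linear maps. The blocks of $d$ and $d'$ that meet $\Sigma$ have index at most $e-1\le i+5$. By (\ref{eq:cuts}), these blocks and their windows lie in $[d-2b^{i+11},d)$. The set of candidates depends only on the coordinates of $s$, $z$ and $x'|_{[0,c)}$ in this interval. As these data vary, at most $p^{6b^{i+11}}$ sets of candidates therefore arise.

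Put $\rho=7b^{11}$. Any $\rho$ fixed vectors that are linearly independent over $\K_m$ all lie in the kernel of $T_{d,i}$ with probability $p^{-\rho|J|}\le p^{-7b^{i+11}}$. We apply this to the differences $y_1-y_0,\ldots,y_\rho-y_0$, whenever $y_0,\ldots,y_\rho$ belong to one set of candidates and these differences are independent. The total probability is at most
\[p^{6b^{i+11}}\,Z^{\rho+1}\,p^{-7b^{i+11}}\le Z^{\rho+1}p^{-b^m}.\]
Outside this event, for all $s$, $z$ and $x'|_{[0,c)}$, the differences of the solutions span a space of dimension less than $\rho$ over $\K_m$. Since $[\K_m:\K_{m'}]\le b^5$, the solutions lie in an affine subspace of $V_\Sigma$ of dimension at most $7b^{16}$ over $\K_{m'}$. By (B), this subspace contains at most $2^{7b^{16}}$ candidates.
\end{proof}

The levels far below $d$ are handled by a separation property.

\begin{lemma}\label{lem:far}
Let $d$ have epoch $m$. With probability at least $1-p^{-b^m}$, there are no distinct points $(x,y),(\tilde x,\tilde y)\in G_d$ such that both $x-\tilde x$ and $y-\tilde y$ are supported on $[0,b^{m+k-4})$.
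\end{lemma}

\begin{proof}
Let $h=m+k-3$. The window $W_h(d)=[0,c_{m+k-1}(d))$ contains $[0,b^{h-1})$. For two such points, $x-\tilde x$ and $y-\tilde y$ vanish on $I_h(d)$. Hence $x-\tilde x$ is a nonzero vector of $V_{[0,b^{h-1})}$ in the kernel of $T_{d,h}$. Such a vector exists with probability at most $p^{b^{h-1}-b^h}\le p^{-b^m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Each epoch has fewer than $b^{k+1}$ levels. If $m_0$ is large, the failure probabilities in Lemmas \ref{lem:near} and \ref{lem:far} therefore sum to less than $1$. We fix linear maps for which all their conclusions hold.

Let $\beta=2p$, and represent elements of $\F_p$ by integers in $[0,p)$. We encode a point as
\[\iota(x,y)=\sum_{r\ge0}(x_r+\beta y_r)\beta^{2r}.\]
Number the levels consecutively, and let $\mu(d)\in[0,H)$ be the number of $d$ reduced modulo $H$. We define
\[A=\bigcup_d\big\{\mu(d)+H\big(\beta^{2d}+\iota(w)\big):w\in G_d\big\}.\]
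The elements of level $d$ lie in $[H\beta^{2d},2H\beta^{2d})$.

Suppose that $n=a+a'$, where $a$ and $a'$ encode points $w$ and $w'$ of levels $d\ge d'$. Then $H\beta^{2d}\le n<4H\beta^{2d}$, so $n$ determines $d$. Let $m$ be its epoch.

Among the levels near $d$, the residue of $n$ modulo $H$ allows at most one value of $d'$. For this value, $n$ determines $\iota(w)+\iota(w')$. There are no carries in this sum, so $n$ determines $w+w'$. By Lemma \ref{lem:near}, there are at most $2^{k+8b^{16}}$ such representations.

If $d'$ is not near $d$, then $a'<2H\beta^{2b^{m+k-5}}$. Two representations of this kind give points $w_1,w_2\in G_d$ with $|\iota(w_1)-\iota(w_2)|<2\beta^{2b^{m+k-5}}$. Two encodings whose highest differing digit is in position $j$ differ by at least $\beta^j/2$. Hence $w_1$ and $w_2$ agree in all coordinates $r\ge b^{m+k-4}$, and $w_1=w_2$ by Lemma \ref{lem:far}. We conclude that $A$ is a $B_2[2^{k+8b^{16}}+1]$ set.

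Consecutive levels $d<d^+$ satisfy $d^+\le(1+b^{-k})d$. If $2H\beta^{2d}\le N<2H\beta^{2d^+}$, then $|A\cap[0,N]|\ge p^d$. Therefore
\[\liminf_{N\to\infty}\frac{\log|A\cap[0,N]|}{\log N}\ge\frac{\log p}{2(1+b^{-k})\log(2p)}>\frac12-b^{-k},\]
provided that $p$ was chosen large enough.

Finally, given a large $g$, let $k=\lfloor\frac1{10}\log_2g\rfloor$, and let $b$ be the largest even integer not exceeding $k^{1/16}$. Then $2^{k+8b^{16}}+1\le2^{9k}+1\le g$. Moreover $k\log b\gg\log g\log\log g$, so $b^{-k}\le g^{-c\log\log g}$ for an absolute constant $c>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bl} T. F. Bloom, Erd\H{o}s Problems, \texttt{www.erdosproblems.com}.

\bibitem{Bo} J. Bourgain, Bounded orthogonal systems and the $\Lambda(p)$-set problem, Acta Math. 162 (1989), 227--245.

\bibitem{C1} J. Cilleruelo, Probabilistic constructions of $B_2[g]$ sequences, Acta Math. Sin. (Engl. Ser.) 26 (2010), 1309--1314.

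\bibitem{C2} J. Cilleruelo, Infinite Sidon sequences, Adv. Math. 255 (2014), 474--486.

\bibitem{C3} J. Cilleruelo, A greedy algorithm for $B_h[g]$ sequences, J. Combin. Theory Ser. A 150 (2017), 323--327.

\bibitem{CLO} D. Cox, J. Little and D. O'Shea, Using Algebraic Geometry, 2nd ed., Springer, 2005.

\bibitem{E1} P. Erd\H{o}s, On a problem of Sidon in additive number theory, Acta Sci. Math. (Szeged) 15 (1954), 255--259.

\bibitem{E2} P. Erd\H{o}s, Problems and results in additive number theory, Colloque sur la Th\'eorie des Nombres (Bruxelles, 1955), 1956, 127--137.

\bibitem{ER} P. Erd\H{o}s and A. R\'enyi, Additive properties of random sequences of positive integers, Acta Arith. 6 (1960), 83--110.

\bibitem{ET} P. Erd\H{o}s and P. Tur\'an, On a problem of Sidon in additive number theory, and on some related problems, J. London Math. Soc. 16 (1941), 212--215.

\bibitem{Fu} W. Fulton, Intersection Theory, 2nd ed., Springer, 1998.

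\bibitem{HR} H. Halberstam and K. F. Roth, Sequences, 2nd ed., Springer, 1983.

\bibitem{JPSZ} V. Jain, H. T. Pham, M. Sawhney and D. Zakharov, An explicit economical additive basis, arXiv:2405.08650.

\bibitem{LP} I. {\L}aba and M. Pramanik, Arithmetic progressions in sets of fractional dimension, Geom. Funct. Anal. 19 (2009), 429--456.

\bibitem{LL} A. Lewko and M. Lewko, On the structure of sets of large doubling, arXiv:1003.4561.

\bibitem{OB} K. O'Bryant, On the thickness of infinite generalized Sidon sets, I and II, arXiv:2606.28651 and arXiv:2607.23795.

\bibitem{R1} I. Z. Ruzsa, A just basis, Monatsh. Math. 109 (1990), 145--151.

\bibitem{R2} I. Z. Ruzsa, An infinite Sidon sequence, J. Number Theory 68 (1998), 63--71.

\end{thebibliography}

\end{document}
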